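\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cJ{{\mathcal J}}
\def\eps{\epsilon}
\newcommand{\pf}[1][Proof]{\medskip\noindent{\bf #1.} }
\newcommand{\epf}{\hfill\fbox{}\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{The Covariance of Percolation Crossings\\ under Exclusion Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Broman, Garban and Steif proved that crossing events of critical percolation on the triangular lattice decorrelate under a medium-range exclusion process. We find the exact asymptotics of this covariance, uniformly over all times. It is the covariance under independent resampling plus one explicit term, built from the influences and the heat kernel of a single particle.

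The formula holds up to constant factors for the exclusion process on every weighted graph whose degrees are bounded above and below. Its relative error tends to zero as soon as a particle that has jumped is spread over many sites. In that case only the one-particle part survives at large times, and we determine the optimal error in this linear approximation.
\end{abstract}

\tableofcontents

\section{Introduction}

A sequence of events is noise sensitive, in the sense of Benjamini, Kalai and Schramm \cite{BKS}, if resampling a small fraction of the bits makes the events nearly independent of their former values. Broman, Garban and Steif \cite{BGS} asked what happens if the bits are instead shuffled by a symmetric exclusion process. Their main example, percolation crossings, is the subject of this paper.

Fix $a,b>0$. For $n\ge n_0(a,b)$, let $D$ be the set of sites of the triangular lattice $\T$ in $[0,an]\times[0,bn]$. Each site has one of two colours, open or closed, independently with probability $1/2$. Let $f=f_n$ be the indicator that an open path in $D$ joins the leftmost site of some row to the rightmost site of some row. The \emph{influence} $I_x$ is the probability that $x$ is pivotal for $f$.

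\begin{definition}
Fix $\rho\in(0,1]$. A \emph{kernel} is a symmetric function $K:V\times V\to[0,\infty)$ on a countable set $V\supseteq D$, vanishing on the diagonal, whose degrees $r_x=\sum_yK(x,y)$ lie in $[\rho,1]$.
\end{definition}

\noindent
The kernel may depend on $n$ and need have no relation to the geometry of $\T$. Throughout, $c$, $C$ and the constants in $\asymp$ depend only on $a,b,\rho$.

The exclusion process $\eta_t$ starts from fair independent bits on $V$ and exchanges the bits at each edge $\{x,y\}$ at rate $K(x,y)$. We study
\[
X_t=\E[f(\eta_0)f(\eta_t)]-\E[f]^2 .
\]
Let $N_t$ be the same covariance for the dynamics that resamples each site $x$ independently at rate $r_x$. Its order is known. Let $\alpha_4(r,R)$ be the alternating four-arm probability, with $\alpha_4(R)=\alpha_4(1,R)=R^{-5/4+o(1)}$. For $s\in(0,1]$ put $\ell(s)=\min\{k\ge1:k^2\alpha_4(k)\ge1/s\}$ and
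\[
\Psi_n(s)=\begin{cases}1&\text{if }n\le\ell(s),\\ (n/\ell(s))^2\,\alpha_4(\ell(s),n)^2&\text{if }n>\ell(s).\end{cases}
\]
By the work of Garban, Pete and Schramm \cite[Theorem 1.1 and the comments after it]{GPS}, see also Tassion and Vanneuville \cite{TV},
\begin{equation}\label{e.GPS}
N_t\asymp\Psi_n(t)\qquad(0<t\le1).
\end{equation}

For the exclusion process, the basic result is the following.

\begin{theorem}[{\cite[Theorem 1.20]{BGS}}]\label{t.BGS}
Let $0<\alpha<1$, and let $K(x,\cdot)$ be uniform on the other sites of $\T$ within distance $n^\alpha$ of $x$. Then $X_t\to0$ as $n\to\infty$ for each $t>0$.
\end{theorem}

\noindent
The same paper treats the complete graph, and conjectures that for the nearest-neighbour kernel $X_{t_n}\to0$ whenever $t_nn^2\alpha_4(n)\to\infty$. Garban and Vanneuville \cite{GV} developed its spectral method for heavy-tailed kernels, far enough to produce exceptional times. Forsstr\"om \cite{F} studied how exclusion sensitivity depends on the graph. None of these works determines the order of $X_t$ at a fixed time, or its behaviour at large times.

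Let $p_t(x,y)$ be the transition probabilities of a single particle, that is, of the random walk with jump rates $K$. The probability of being at $y$ at time $t$ after at least one jump is
\[
q_t(x,y)=p_t(x,y)-e^{-tr_x}1_{x=y}.
\]
Define
\[
Y_t=N_t+\frac14\sum_{x,y}I_xI_y\,q_t(x,y),\qquad
\delta_t=\frac{\sup_{x,y}q_t(x,y)}{t\wedge1}\le1 .
\]
Our main result is that $Y_t$ describes $X_t$ at all times.

\begin{theorem}\label{t.main}
There is $\beta=\beta(\rho)>0$ such that for every $n$, every kernel and every $t>0$,
\[
|X_t-Y_t|\le C\delta_t^{\beta}\,Y_t\qquad\text{and}\qquad X_t\ge Y_t/2 .
\]
\end{theorem}

\noindent{\bf Remark:} In particular $X_t\asymp Y_t$ always. Put $\kappa=\sup K$. Conditioning on the last jump gives $\delta_t\le\kappa/\rho$. So if $\kappa\to0$, as in Theorem \ref{t.BGS} or on the complete graph, then $X_t/Y_t\to1$ uniformly in $t\in(0,\infty)$.

\medskip
At large times we can identify the best error term. Let
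\[
L_t=\frac14\sum_{x,y}I_xI_y\,p_t(x,y),\qquad m_t=\Bigl(\sup_{x,y}p_t(x,y)\Bigr)^{-1/2}.
\]

\begin{theorem}\label{t.long}
For every $n$, every kernel and every $t\ge1$,
\[
0\le X_t-L_t\le C\,m_t^2\,\alpha_4(m_t)^2\,L_t .
\]
This is optimal up to the constant: for all large $n$ there are a kernel and a time $t\ge 1$ with $m_t\asymp n$ and $X_t-L_t\ge c\,m_t^2\alpha_4(m_t)^2L_t$.
\end{theorem}

\noindent{\bf Remark:} The relative error is $m_t^{-1/2+o(1)}$, which is $t^{-1/4+o(1)}$ for the nearest-neighbour kernel. Now $X_t$ is the variance of $\E[f(\eta_{t/2})\mid\eta_0]$, and $L_t$ is the variance of its linear part. So the best prediction of a crossing becomes a \emph{linear} function of the initial colours, uniformly in $n$, although the linear part of $f$ itself has variance only $n^{-1/2+o(1)}$. This is an analogue, for a global event, of the Boltzmann--Gibbs principle for local functions \cite{BR}.

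\begin{corollary}\label{c.range}
Let $1\le k\le n$, and let $K(x,\cdot)$ be the uniform distribution on the other sites of $\T$ within distance $k$ of $x$. Then for all $t>0$,
\[
X_t\asymp\Psi_n(t\wedge1)\,\min\Bigl\{1,\frac{n^2}{k^2t}\Bigr\}
\qquad\text{and}\qquad |X_t-Y_t|\le Ck^{-2\beta}Y_t .
\]
\end{corollary}

\noindent
Thus the covariance in Theorem \ref{t.BGS} is $(1+O(n^{-2\alpha\beta}))Y_t$. At a fixed time it has order $n^2\alpha_4(n)^2=n^{-1/2+o(1)}$. It keeps this order until time $n^{2-2\alpha}$ and then decays like $1/t$. The case $k=1$ also contains the conjecture mentioned above.

\medskip
The main step of the proof shows that arm events decorrelate under any exclusion process, even after conditioning on the paths of two particles. These events are not monotone, and under a general kernel distant annuli do not evolve independently. We deal with both problems by replacing the exclusion process with a noise that acts separately on small hexagons.

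Several of the ideas come from earlier work. Comparing two perturbations through local modifications is the method of Aizenman and Grimmett \cite{AG}; see \cite{BBR} for the care that the modifications require. Expanding arm events along their pivotal sites follows Kesten \cite{K} and \cite{TV}. Local configurations that make a site irrelevant were recently used to study the spectral sample in \cite{Sh}. The use of Liggett's inequality, and the idea that a displaced spectral set is atypical, are taken from \cite{BGS}.

Section \ref{s.prelim} fixes notation and lists the percolation estimates that we quote. Section \ref{s.tools} contains three elementary lemmas, which are applied to arm events in Section \ref{s.arms}. Theorem \ref{t.long} is proved in Section \ref{s.long}, and Theorem \ref{t.main} and Corollary \ref{c.range} in Section \ref{s.all}. Section \ref{s.disc} describes what is left open.

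\section{Fourier--Walsh decomposition and arm events}\label{s.prelim}

Let $\chi_S(\omega)=\prod_{x\in S}(2\omega_x-1)$ and $\hat h(S)=\E[h\chi_S]$. Put $\partial_xh=h|_{\omega_x=1}-h|_{\omega_x=0}$ and $\partial_S=\prod_{x\in S}\partial_x$. Since $f$ is increasing, $\hat f(\{x\})=I_x/2$. We identify events with their indicators, write $\|\cdot\|$ for the $L^2$ norm, and for an operator $Q$ write
\[
Q[h]=\E[h\,Qh].
\]
The operator $E_U$ averages over the bits in $U$. Resampling in $U$ is given by $T^U_v\chi_S=e^{-v|S\cap U|}\chi_S$, and we omit $U$ when all bits are resampled. Differentiating in $v$ gives
\begin{equation}\label{e.russo}
T_s^U[h]-\|E_Uh\|^2=\frac14\sum_{u\in U}\int_s^\infty e^{-v}\,T^U_v[\partial_uh]\,dv .
\end{equation}

Let $\pi_t$ be the permutation of $V$ produced by the exchanges up to time $t$. A permutation acts on functions by the isometry $U_\pi h(\omega)=h(\omega\circ\pi)$, and $U_\pi\chi_S=\chi_{\pi S}$. The exclusion semigroup $P_t=\E U_{\pi_t}$ is self-adjoint and preserves each level $|S|=k$. Hence
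\begin{equation}\label{e.levels}
X_t=\sum_{S\ne\emptyset}\hat f(S)\,\E\hat f(\pi_tS)=\sum_{S\ne\emptyset}\widehat{P_{t/2}f}(S)^2,
\end{equation}
and the two sums agree level by level. Level one contributes $L_t$. With $r(S)=\sum_{x\in S}r_x$, we also have
\begin{equation}\label{e.Y}
N_t=\sum_{S\neq\emptyset}\hat f(S)^2e^{-tr(S)},\qquad Y_t=L_t+\sum_{|S|\ge2}\hat f(S)^2e^{-tr(S)}.
\end{equation}

\begin{lemma}\label{l.lower}
$X_t\ge\max(L_t,N_t)\ge Y_t/2$.
\end{lemma}

\pf By \eqref{e.levels}, $X_t\ge L_t$. Fix $\pi_t$ and let $W$ be the set of points that it moves. Given the bits outside $W$, the functions $f$ and $U_{\pi_t}f$ are increasing and both have mean $E_Wf$. Harris' inequality gives $\E[f\,U_{\pi_t}f]\ge\sum_{S\cap W=\emptyset}\hat f(S)^2$. Since $\P(S\cap W=\emptyset)\ge e^{-tr(S)}$, we get $X_t\ge N_t$. Finally $Y_t\le L_t+N_t$. \epf

We write $|x-y|$ for the graph distance in $\T$. The ball $B(x,k)$ is a hexagon, and its boundary is the \emph{$k$-ring} of $x$.

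Let $\Sigma$ be the plane, an axis-parallel half-plane with a point $z$ on its boundary, or an axis-parallel quadrant with corner $z$. A \emph{region} is a set $\{u\in\T\cap\Sigma:r\le\|u-z\|_\infty\le R\}$. Its \emph{arm event} $\cA(r,R)$ asks for four, three or two paths respectively, of alternating colours, from the inner to the outer boundary. Inner radii below $10$ are read as $10$, and for $R<2r$ the event is the whole space. The probability is denoted by $\alpha(r,R)$, or by $\alpha_4,\alpha_3^+,\alpha_2^{++}$ according to the type. We quote the following facts.

\begin{enumerate}
\item[(A1)] We have $\alpha(r,R)\asymp\alpha(r,r')\alpha(r',R)$ for $r\le r'\le R$. Changing the radii by bounded factors changes $\alpha$ by a bounded factor \cite{K,N}.
\item[(A2)] We have $\alpha_4(r,R)=(r/R)^{5/4+o(1)}$, $\alpha_3^+(r,R)\asymp(r/R)^2$ and $\alpha_2^{++}(r,R)=(r/R)^{2+o(1)}$. The exponent is $5/48$ for one arm in the plane and $10/3$ for four alternating arms in a half-plane \cite{LSW,SW,GS}.
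\item[(A3)] For the four-arm event, $T_s[\cA(r,R)]\le C\alpha_4(r,R)^2$ if $r\ge\ell(s)$ \cite[Theorem 1.4]{TV}.
\end{enumerate}

\noindent
By (A1) and (A2), for $0<s\le v\le1$ and $d\ge1$,
\begin{gather}
s\,d^2\alpha_4(d)\alpha_4(\ell(s),d)\le C\Psi_d(s)\le C(\ell(s)/d)^{1/10},\label{e.psi}\\
\Psi_d(s)\le C\,(v/s)\Psi_d(v),\qquad \ell(v)\le C\,(s/v)\ell(s),\qquad \ell(s/2)\le C\ell(s).\label{e.doubling}
\end{gather}
Let $\cA_u(d)$ be the event that $u$ has four alternating arms, starting at its neighbours, to distance $d$. For $d<1$ this is the whole space. By (A3) and independence, $T_v[\cA_u(d)]\le C\alpha_4(d)\alpha_4(\ell(v),d)$ for $v\le1$. Together with \eqref{e.psi}, \eqref{e.doubling} and monotonicity in $v$, this gives
\begin{equation}\label{e.int}
\int_s^\infty e^{-v}\,T_v[\cA_u(d)]\,dv\le Cd^{-2}(\ell(s)/d)^{1/10}.
\end{equation}

For $x\in D$, let $d_1-1$ and $d_2-1$ be its distances to the boundary and to the nearest corner of the rectangle. For $r\geq 1$ and $R\le n$, let $\cB_x(r,R)$ be the intersection of three arm events:
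\begin{itemize}
\item in the plane around $x$, with radii $r$ and $R\wedge d_1$;
\item in the half-plane around the nearest boundary point, with radii $r\vee d_1$ and $R\wedge d_2$;
\item in the quadrant around the nearest corner, with radii $r\vee d_2$ and $R$.
\end{itemize}
In each case we multiply the inner radius, and divide the outer radius, by a large constant. The regions of the nontrivial events then lie in $D$, far from each other, at distances between $10r$ and $R/10$ from $x$. If $x$ is pivotal, then $\cB_x(r,R)$ occurs. Its probability $\theta_x(r,R)$ satisfies (A1), and
\begin{equation}\label{e.infl}
\theta_x(r,R)\le C\alpha_4(r,R),\qquad I_x\asymp\theta_x(1,n).
\end{equation}
The first bound follows from (A2). The second is the standard description of the influences, whose lower bound comes from separation of arms; see \cite{K}, \cite[Section 4]{N} and \cite[Chapter VI]{GS}.

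\section{Local noises and local modifications}\label{s.tools}

A \emph{local projection} on a finite set $W$ is an operator $G$, acting only on the bits in $W$, such that $1-G$ is a conditional expectation. We use three kinds: $1-E_W$; the operator $G_e=\frac12(1-U_{\sigma_e})$, where $\sigma_e$ transposes the ends of the edge $e$; and $1_{\cF}(1-E_{\{x\}})$, where the event $\cF$ does not involve $x$.

A \emph{block noise} is a finite product $Q=\prod_i(1-\eps_iG_i)$, where $\eps_i\in[0,1/2]$ and the $G_i$ are local projections on disjoint sets. Note that $Q[\cdot]^{1/2}$ is a norm.

\begin{lemma}\label{l.block}
Let $Q$ be a block noise.
\begin{enumerate}
\item If $|h|\le h'$, then $Q[h]\le Q[h']$.
\item If a linear operator $A$ acts on at most $k$ bits, then $Q[Ah]\le2^k\|A\|^2Q[h]$. This applies in particular to fixing the values of $k$ bits.
\item Let $G_i,G_i'$ be local projections on $W_i$, for finitely many disjoint sets $W_i$. Suppose that $Q'[G_i'h]\le\lambda Q'[G_ih]$ for all $i$ and all block noises $Q'$, where $\lambda\ge1$. Then for $0\le\eps\le1/2$,
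\[
\prod_i(1-\eps G_i)[h]\le\prod_i\Bigl(1-\frac\eps\lambda G_i'\Bigr)[h].
\]
\end{enumerate}
\end{lemma}

\pf Part 1 holds because $Q$ preserves positivity. For part 2, let $Q'$ be the product of the factors that do not touch the $k$ bits. It commutes with $A$, and $2^{-k}Q'\le Q\le Q'$. For part 3, replace the factors one at a time. If $Q'$ is the product of the current factors other than the $i$th, the quadratic form changes by $\eps Q'[G_ih]-\frac\eps\lambda Q'[G_i'h]\ge0$. \epf

A \emph{stirring permutation} is the permutation $\pi$ produced by exchanges with deterministic, possibly time-dependent, rates during a bounded time interval. Let $w_e$ be the integrated rate of the edge $e$. We always assume that $w_x:=\sum_{e\ni x}w_e\le1$.

Construct $\pi$ from Poisson clocks of twice these rates, tossing a fair coin at each ring to decide whether to exchange. Let $M$ be the set of edges that ring exactly once while no other edge meeting them rings. It is a matching, and its transpositions commute with all the others. Averaging first over the coins of $M$ and using Jensen's inequality, we obtain
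\begin{equation}\label{e.jensen}
\|\E U_\pi h\|^2\le\E\prod_{e\in M}(1-G_e)[h]
\end{equation}
for any function $h$ of finitely many bits. The proof of the next lemma follows that of Janson's inequality \cite{J}.

\begin{lemma}\label{l.match}
For every set $J$ of edges with $w(J):=\sum_{e\in J}w_e<\infty$ and every $\lambda\in[0,1]$, we have $\E e^{-\lambda|M\cap J|}\le e^{-c\lambda w(J)}$.
\end{lemma}

\pf Let $Z=|M\cap J|$ and $\psi(\lambda)=\E e^{-\lambda Z}$. Fix $e\in J$. The number $\zeta$ of rings on edges meeting $e$, including $e$, is Poisson with mean at most $4$. Let $Z'$ be the value of $Z$ after these rings are erased; it is independent of them. Adding one ring removes at most two edges from $M$, so $Z\ge Z'-2\zeta$ and $\psi(\lambda)\le C\,\E e^{-\lambda Z'}$. On $\{e\in M\}$ we have $Z=Z'+1$. Therefore
\[
\E[1_{e\in M}e^{-\lambda Z}]=\P(e\in M)\,e^{-\lambda}\,\E e^{-\lambda Z'}\ge cw_e\psi(\lambda).
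\]
Summing over $e$ gives $-\psi'\ge cw(J)\psi$. \epf

\begin{lemma}\label{l.surgery}
Let $\Lambda$ be a hexagon containing $B(x,6)$, and suppose that some $u\in B(x,4)$ has four alternating arms to $\partial\Lambda$. One can recolour $B(x,5)$ so that $x$ has four alternating arms to $\partial\Lambda$ and, in addition, a prescribed one of the following holds.
\begin{enumerate}
\item[(a)] The $2$-ring of $x$ has exactly four colour changes.
\item[(b)] For a given $y\in B(x,2)\setminus\{x\}$, the arms avoid $y$, and the $1$-ring of $y$ has at most two colour changes whatever the colour of $x$.
\end{enumerate}
\end{lemma}

\pf We first claim that for $k\ge2$, any four sites $v_1,\dots,v_4$ of the $k$-ring of $x$ can be joined to $x$ by paths in $B(x,k)$ that are disjoint except at $x$. For $k=5$ we claim that the paths can also avoid $y$.

Otherwise, by Menger's theorem, some set $Z\not\ni x$ of at most three sites, together with $y$ in the second case, meets all paths from $x$ to the $v_i$. Take any $v_i\notin Z$. Join a new vertex $\infty$ to the $k$-ring. This gives a triangulation of the sphere, so $Z\cup\{y,\infty\}$ contains an induced cycle separating $x$ from $v_i$. A cycle of length at most four in $\T$ encloses no site. So the cycle consists of $\infty$ and a path of at most four sites with its ends on the ring. Such a path cannot reach $y$, so it lies in $Z$. Two sites of the ring at distance at most two are at the same distance along the ring. Hence $Z$ consists of two ring sites and one inner site, and $v_i$ is the single ring site between the two. This leaves only three possible positions for $v_1,\dots,v_4$, a contradiction.

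Now follow the arms of $u$ from $\partial\Lambda$ until they first meet $B(x,5)$. Continue them to $x$ along the paths of the claim, giving each path the colour of its arm.

For (b), the site $y$ lies in a sector bounded by an open arm $\gamma$ and a closed arm $\gamma'$, and its $1$-ring meets no other arm. By planarity, the disjoint connected sets $\gamma\cup\{x\}$ and $\gamma'$ do not interlace on this ring, and neither do $\gamma$ and $\gamma'\cup\{x\}$. So the remaining sites of the ring can be coloured as required.

For (a), repeat the construction in $B(x,2)$, with entry points $v_1,\dots,v_4$ in cyclic order. By planarity, the arc of the $2$-ring from $v_i$ to $v_{i+1}$ meets only the paths from these two sites, and all visits of the first precede all visits of the second. So each arc can be completed with exactly one colour change. \epf

\section{Arm events under the exclusion process}\label{s.arms}

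For $x\in5\T$, call $B(x,2)$ the \emph{cell} of $x$, and call the $5\times5$ rhombus centred at $x$ its \emph{tile}. The tiles partition $\T$, and each contains its cell. Let $\bar E_x$ denote averaging over the tile of $x$.

\begin{proposition}\label{p.arms}
Let $s\in(0,1]$. Let $h$ be the intersection of at most nine arm events $\cA_i(r_i,R_i)$ whose regions lie in $D$, with no two regions meeting the same tile. Let $\pi$ be a stirring permutation of $V$ with $w_x\ge s$ for all but at most $2+4/\rho$ sites $x\in D$. Then $T_s[h]$ and $\|\E U_\pi h\|^2$ are both at most
\[
C\prod_i\P\bigl(\cA_i(r_i,R_i)\bigr)\,\P\bigl(\cA_i(r_i\vee\ell(s),R_i)\bigr).
\]
\end{proposition}

We keep this setting throughout the section and write $\ell=\ell(s)$. Call $x\in5\T$ \emph{interior} if $B(x,4)$ lies in one of the regions. Let $\cF_x$ be the event that the $2$-ring of $x$ has exactly four colour changes. A \emph{cell projection} at $x$ is one of the $19$ operators
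\[
1_{\cF_x}(1-E_{\{x\}}),\qquad G_{\{x,y\}}\quad\text{for }y\in B(x,2)\setminus\{x\}.
\]
The first step replaces $\pi$ by a noise that acts on each cell separately.

\begin{lemma}\label{l.local}
There are $\eps\asymp s$ with $\eps\le s/2$, and a cell projection $G_x$ at each interior $x$, such that $Q=\prod_x(1-\eps G_x)$ satisfies $\|\E U_\pi h\|^2\le CQ[h]$.
\end{lemma}

\pf Let $x$ be interior and let $y\in V\setminus B(x,2)$ be arbitrary. We claim that for every block noise $Q'$,
\begin{equation}\label{e.far}
Q'[1_{\cF_x}(1-E_{\{x\}})h]\le CQ'[G_{\{x,y\}}h].
\end{equation}
Fix a colouring of the $2$-ring with four colour changes. Inside the cell, either the two open arcs are connected or the two closed arcs are, but not both. Let $\gamma$ be the indicator of the first case. Then $h$ depends on $B(x,1)$ only through $\gamma$. Let $h_{ij}$ be its value when $\gamma=i$ and $\omega_y=j$, as a function of the remaining bits.

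If $\gamma$ does not depend on $\omega_x$, then $\partial_xh=0$ for this colouring. Otherwise some colouring of the $1$-ring gives $\gamma=\omega_x$, while the closed and the open colourings give $\gamma\equiv0$ and $\gamma\equiv1$. Restricting $2G_{\{x,y\}}h$ to these three colourings and to $(\omega_x,\omega_y)=(1,0)$ yields
\[
h_{10}-h_{01},\qquad h_{00}-h_{01},\qquad h_{10}-h_{11}.
\]
Both $h_{10}-h_{00}$ and $h_{11}-h_{01}$ are differences of two of these functions, and $\partial_xh=(h_{1\omega_y}-h_{0\omega_y})\,\partial_x\gamma$. So \eqref{e.far} follows from part 2 of Lemma \ref{l.block}.

Let $x$ be interior with $w_x\ge s$. Split the edges at $x$ into $19$ classes: the $18$ single edges within the cell, and the set of all other edges. Choose a class $J_x$ with $w(J_x)\ge s/19$. Let $G_x=G_e$ if $J_x$ is a single edge $e$ within the cell, and let $G_x=1_{\cF_x}(1-E_{\{x\}})$ otherwise.

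Say that $x$ is \emph{hit} if $M$ contains an edge $e_x\in J_x$. Toss a new fair coin for each cell. A hit site $x$ is \emph{kept} if its coin shows heads and, in case $e_x$ ends in another cell, the coin of that cell shows tails. The sets $B(x,2)\cup e_x$ of kept sites are disjoint. By \eqref{e.jensen}, \eqref{e.far} and part 3 of Lemma \ref{l.block}, there is an absolute constant $c_1>0$ such that
\begin{equation}\label{e.kept}
\|\E U_\pi h\|^2\le\E\prod_{x\text{ kept}}(1-\tfrac12G_{e_x})[h]\le\E\prod_{x\text{ kept}}(1-c_1G_x)[h].
\end{equation}

The $G_x$ are deterministic commuting projections. Consider the joint eigenspace on which $G_x=1$ exactly for $x$ in a set $S$. There the last product equals $(1-c_1)^{\#\{\text{kept sites of }S\}}$. Given $M$, each hit site is kept with probability at least $1/4$. This event involves at most two coins, and each coin is involved in at most $20$ such events. So a proportion at least $1/39$ of the hit sites of $S$ have independent events. The number of hit sites in $S$ is at least $|M\cap J|$, where $J=\bigcup_{x\in S}J_x$ has $w(J)\ge s|S|/38$. Lemma \ref{l.match} now bounds the expected eigenvalue by
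\[
\E(1-c_1/4)^{|M\cap J|/39}\le e^{-cs|S|}\le(1-\eps)^{|S|}
\]
for a suitable $\eps\asymp s$. Hence \eqref{e.kept} is at most $\prod_x(1-\eps G_x)[h]$.

Finally, choose any cell projection at each of the boundedly many interior sites with $w_x<s$. Each new factor reduces the quadratic form by a factor of at most $2$. \epf

Fix $Q$ and $\eps$ as in Lemma \ref{l.local}. The second step bounds four-arm events on average over their centres. The point is that they are the pivotal events of a function which is \emph{increasing} in the relevant bits.

\begin{lemma}\label{l.apriori}
If $d\geq 1$ and $B(z,d)$ lies in one of the regions, then
\[
\eps\sum_{u\in B(z,d/16)}Q[\cA_u(d)]\le C(\ell/d)^{1/10}.
\]
\end{lemma}

\pf We may assume that $d$ is large. Let $\Lambda=B(z,d/4)$, and let $-F$ be the number of open clusters of $\Lambda$ that meet $\partial\Lambda$. For $u\in\Lambda\setminus\partial\Lambda$ we have $\partial_uF\in\{0,1,2\}$, and $\partial_uF>0$ exactly when $u$ has four alternating arms to $\partial\Lambda$. In this proof $x$ ranges over $5\T\cap B(z,d/8)$, and $U$ is the union of the corresponding tiles.

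Let $u$ be in the tile of $x$. Call a colouring $\xi$ of $B(x,5)\setminus\{x\}$ good if it has the ring property in Lemma \ref{l.surgery}: the one in (a) when $G_x=1_{\cF_x}(1-E_{\{x\}})$, and the one in (b) when $G_x=G_{\{x,y\}}$. Write $F^\xi$ for $F$ with these bits fixed. That lemma gives
\[
0\le\partial_uF\le2\sum_{\xi\text{ good}}\partial_xF^\xi .
\]
Each $\partial_xF^\xi$ is a restriction of $2G_xF$. In case (a) this is immediate. In case (b) it holds because the colour of $y$ does not affect $F$ when its $1$-ring has at most two colour changes. Parts 1 and 2 of Lemma \ref{l.block} therefore give, for every block noise $Q'$,
\begin{equation}\label{e.control}
Q'[\partial_uF]\le CQ'[G_xF]\qquad\text{and hence}\qquad Q'[(1-\bar E_x)F]\le CQ'[G_xF].
\end{equation}

Let $Q_\eps=\prod_x(1-\eps G_x)$, so that $Q\le Q_\eps$. Decompose $F$ according to the eigenvalue $k$ of $\sum_xG_x$. We have $\eps k(1-\eps)^k\le(1-\eps/2)^k$, and the range of $E_U$ lies in the eigenspace $k=0$. Thus
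\[
\eps\sum_{u\in U}Q[\partial_uF]\le C\eps\sum_xQ_\eps[G_xF]\le C\bigl(Q_{\eps/2}[F]-\|E_UF\|^2\bigr).
\]
By \eqref{e.control}, part 3 of Lemma \ref{l.block}, and the fact that a tile has $25$ sites,
\[
Q_{\eps/2}[F]\le\prod_x\bigl(1-c\eps(1-\bar E_x)\bigr)[F]\le T^U_{c\eps/25}[F].
\]

Now apply \eqref{e.russo}. There are $O(d)$ sites $u\in U$ at each distance $j$ from $U^c$. For such $u$, independence gives $T_v^U[\partial_uF]\le CT_v[\cA_u(j/2)]\,\alpha_4(j,d)$. By \eqref{e.int} and (A2),
\[
\eps\sum_{u\in U}Q[\partial_uF]\le C\sum_{j\le d}d\,j^{-2}(\ell/j)^{1/10}(j/d)^{6/5}\le C(\ell/d)^{1/10}.
\]
It remains to note that $1_{\cA_u(d)}\le\partial_uF$ for $u\in B(z,d/16)$. \epf

The last step is an induction on scales. It needs quasi-multiplicativity only for static percolation.

\pf[Proof of Proposition \ref{p.arms}] Put $s'=\eps/25$. The forms $Q[\cdot]$ and $T_{s'}[\cdot]$ factorize over functions that depend on different tiles, and $T_s\le T_{s'}$. By Lemma \ref{l.local}, it is enough to bound these two forms on a single arm event $\cA(r,R)$, with centre $z$ say. For $r\le2^i$ and $2^j\le R$, let $h_{i,j}$ be the indicator of $\cA(2^i,2^j)$. We assume that $2^i\ge C_1\ell$, for a large constant $C_1$.

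The projections $\bar E_x$ commute with each other and with $Q$. With $x$ ranging over the tiles that meet the region,
\[
1\le\prod_x\bigl(1-\eps(1-\bar E_x)\bigr)+\eps\sum_x(1-\bar E_x).
\]
Multiplying by $Q\le1$ and using part 2 of Lemma \ref{l.block}, we get
\begin{equation}\label{e.expand}
Q[h_{i,j}]\le T_{s'}[h_{i,j}]+C\eps\sum_uQ[\partial_uh_{i,j}].
\end{equation}

Consider a site $u$ with $2^k\le\|u-z\|_\infty\le2^{k+1}$, where $i\le k<j$. Let $d\le d'$ be its distances to the boundary and to the nearest corner of the region of $h_{i,j}$. We truncate both to $[1,2^k]$ and round them down to powers of two. Let $\cE_u$ be the event that the region contains
\begin{itemize}
\item three alternating arms in the half-annulus with radii $100d$ and $d'/100$ around the boundary point nearest to $u$, and
\item one arm in the annulus with radii $100d'$ and $2^k/100$ around $u$.
\end{itemize}
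As before, a condition is dropped if its annulus is degenerate. We claim that
\begin{equation}\label{e.piv}
|\partial_uh_{i,j}|\le h_{i,k-1}\,h_{k+2,j}\,1_{\cA_u(d/100)}\,1_{\cE_u}.
\end{equation}

Suppose that $u$ is pivotal. For one colour of $u$ the arms exist, and one of them passes through $u$. This gives the first two factors and the single arm in $\cE_u$. That arm cannot be rerouted to avoid $u$ while keeping its colour and one of its endpoints, since alternation can be read on either the inner or the outer boundary. If $\cA_u(d/100)$ failed, its two branches would be connected near $u$ without using $u$, which is such a rerouting. Suppose next that the half-annulus had no three alternating arms. By duality, all its crossings of one colour would be connected within it, to each other and to its straight boundary. If the straight boundary is part of the inner or outer boundary, we could end the arm there. If it is not, the arm crosses the half-annulus twice and we could short-cut it. This proves \eqref{e.piv}.

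The four factors in \eqref{e.piv} depend on different tiles. Moreover $Q[\cE_u]$ and $T_v[\cE_u]$ are at most $\P(\cE_u)\le C(d/d')^2(d'/2^k)^{\gamma}$, for a fixed $\gamma\in(1/10,5/48)$. Put
\[
\Theta_u=\eps\,Q[\cA_u(d/100)]+\int_{s'}^\infty e^{-v}\,T_v[\cA_u(d/100)]\,dv .
\]
The sites with given $k,d,d'$ can be split into $O(d'/d)$ sets of diameter $d$. By Lemma \ref{l.apriori} and \eqref{e.int}, the sum of $\Theta_u$ over each set is at most $C(\ell/d)^{1/10}$; for bounded $d$ this is trivial. So for each $k$,
\[
\sum_u\Theta_u\P(\cE_u)\le C\sum_{d\le d'\le2^k}\frac{d}{d'}\Bigl(\frac\ell d\Bigr)^{1/10}\Bigl(\frac{d'}{2^k}\Bigr)^{\gamma}\le C\Bigl(\frac{\ell}{2^k}\Bigr)^{1/10},
\]
where $d$ and $d'$ run over powers of two.

Let $\sigma_{i,j}=T_{s'}[h_{i,j}]/\E[h_{i,j}]^2$ and $\sigma'_{i,j}=Q[h_{i,j}]/\E[h_{i,j}]^2$. Both equal $1$ if $j\le i$. From \eqref{e.russo}, \eqref{e.expand}, \eqref{e.piv} and (A1) we obtain
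\begin{align*}
\sigma_{i,j}&\le1+C\sum_{k=i}^{j-1}(\ell/2^k)^{1/10}\,\sigma_{i,k-1}\,\sigma_{k+2,j},\\
\sigma'_{i,j}&\le\sigma_{i,j}+C\sum_{k=i}^{j-1}(\ell/2^k)^{1/10}\,\sigma'_{i,k-1}\,\sigma'_{k+2,j}.
\end{align*}
Choose $C_1$ so that $C\sum_{k\ge i}(\ell/2^k)^{1/10}\le1/9$. Induction on $j-i$ gives $\sigma_{i,j}\le2$ and $\sigma'_{i,j}\le3$.

Take the smallest allowed $i$ and the largest allowed $j$. Then $\cA(r,R)\subseteq\cA(r,2^{i-1}\wedge R)\cap\cA(2^i,2^j)$. On the first event we bound both forms by its probability, and on the second by three times its squared probability. By (A1) this is the required estimate. \epf

\section{Large times: the one-particle term}\label{s.long}

For $s\in(0,1]$ and distinct $x,y\in D$, define
\begin{align*}
\Phi_s(x)^2&=\theta_x(1,n)\,\theta_x(\ell(s),n),\\
\Phi_s(x,y)^2&=\min\{\Phi_s(x)^2,\Phi_s(y)^2\}\,\alpha_4(|x-y|)\,\alpha_4(\ell(s),|x-y|).
\end{align*}
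We regard $\Phi_s\ge0$ as a function of sets of size one or two, equal to zero on sets not contained in $D$. By \eqref{e.infl} and \eqref{e.psi},
\begin{equation}\label{e.sumphi}
\sum_x\Phi_s(x)^2\le C\Psi_n(s)/s .
\end{equation}
The next lemma is the reason for allowing time-dependent rates, with no geometric condition, in Proposition \ref{p.arms}.

\begin{lemma}\label{l.tagged}
Let $t>0$, $s=t\wedge1$ and $|S|\in\{1,2\}$. Then
\[
T_s[\partial_Sf]\le C\Phi_s(S)^2\qquad\text{and}\qquad\|\partial_SP_tf\|\le C\,\E\,\Phi_s(\pi_tS).
\]
\end{lemma}

\pf We have $\partial_xf\le1_{\cB_x(1,n)}$. If $\partial_x\partial_yf\ne0$, then each of $x,y$ is pivotal for some colour of the other. So with $k=|x-y|\wedge n$,
\[
|\partial_x\partial_yf|\le1_{\cB_x(1,k)}\,1_{\cB_y(1,k)}\,1_{\cB_x(k,n)},
\]
and the same holds with $x$ and $y$ interchanged. Proposition \ref{p.arms} and \eqref{e.infl} give the first assertion. Since $\E U_\pi$ preserves positivity, they also give
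\begin{equation}\label{e.stir}
\|\E U_\pi\partial_Sf\|\le C\Phi_s(S)
\end{equation}
for every stirring permutation with $w_x\ge\rho s/2$ at all but $2+4/\rho$ sites.

Tag the particles that start in a set $S'$ with $|S'|=|S|$, and condition on all exchanges that involve a tagged particle. Let $\varphi_v$ be the product of these transpositions up to time $v$. The other exchanges form a Poisson process on the edges that avoid the tagged particles. Conjugating them by $\varphi_v$ shows that $\pi_v=\varphi_v\tilde\pi_v$, where $\tilde\pi$ is produced by the rates
\[
\tilde K_v(x,y)=K(\varphi_vx,\varphi_vy)\,1_{x,y\notin S'} .
\]
The degree of $x\notin S'$ is at most $1$ and at least $\rho-\sum_{y\in S'}K(\varphi_vx,\varphi_vy)$. The subtracted terms sum over $x$ to at most $2$. So on the interval $[0,s]$ we have $w_x\ge\rho s/2$ at all but $2+4/\rho$ sites, and \eqref{e.stir} applies to $\tilde\pi_s$. The evolution of $\tilde\pi$ on $[s,t]$ acts as a contraction, and $U_{\varphi_t}$ is an isometry. Hence the conditional expectation of $U_{\pi_t}\partial_{S'}f$ has norm at most $C\Phi_s(S')$.

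The conditioning determines $\pi_tS'$, and
\[
\partial_SP_tf=\sum_{S'}\E\bigl[1_{\pi_tS'=S}\,U_{\pi_t}\partial_{S'}f\bigr].
\]
Since $\P(\pi_tS'=S)=\P(\pi_tS=S')$, the second assertion follows. \epf

We also use Liggett's inequality \cite[Chapter VIII, Proposition 1.7]{L}: if $\Gamma$ is a bounded, symmetric, positive semidefinite function on $V\times V$ and $x\ne y$, then
\begin{equation}\label{e.liggett}
\E\,\Gamma(\pi_tx,\pi_ty)\le\sum_{x',y'}p_t(x,x')p_t(y,y')\Gamma(x',y').
\end{equation}

\pf[Proof of Theorem \ref{t.long}] Let
\[
\phi(z)=\sum_{k\ge0}\alpha_4(2^k)\exp(-\|z\|_2^2/4^k),\qquad\Gamma(x,y)=\min(I_x,I_y)\,\phi(x-y),
\]
with $\Gamma=0$ outside $D\times D$. By (A1) and (A2), $\phi(z)\asymp\alpha_4(|z|)$. Both factors of $\Gamma$ are positive semidefinite, and hence so is $\Gamma$. For $s\ge1/2$ the length $\ell(s)$ is bounded, so $\Phi_s(x,y)\le C\Gamma(x,y)$ by \eqref{e.infl}. By \eqref{e.levels}, Lemma \ref{l.tagged} and \eqref{e.liggett},
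\begin{align*}
0\le X_t-L_t&\le\sum_{|S|=2}\|\partial_SP_{t/2}f\|^2
\le C\,\|(p_{t/2}\otimes p_{t/2})\Gamma\|_{\ell^2}^2\\
&=C\sum_{x,y,x',y'}\Gamma(x,y)\Gamma(x',y')\,p_t(x,x')p_t(y,y')\\
&\le C\sum_{x,x'\in D}I_xI_{x'}\,p_t(x,x')\,\langle\phi_x,p_t\phi_{x'}\rangle,
\end{align*}
where $\phi_x(y)=\phi(x-y)1_{y\in D}$. The operator $p_t$ is a positive semidefinite contraction of $\ell^2(V)$ with entries at most $m_t^{-2}$. Apply the Cauchy--Schwarz inequality and split $\phi$ at radius $m_t$ to get
\[
\langle\phi_x,p_t\phi_{x'}\rangle\le\frac2{m_t^2}\Bigl(\sum_{|z|\le m_t}\phi(z)\Bigr)^2+2\sum_{|z|>m_t}\phi(z)^2\le Cm_t^2\alpha_4(m_t)^2 .
\]
The last step uses that the four-arm exponent lies strictly between $1$ and $2$. This proves the upper bound.

For optimality, let $W_1,W_2$ be squares of side $\lambda n$ at height $\lambda n$ above the bottom side, with abscissas $an/3$ and $2an/3$. For $x\in W_1$ and $y\in W_2$, view $f$ as a random function of $(\omega_x,\omega_y)$. Then
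\[
4\hat f(\{x,y\})=\P(f=\omega_x\wedge\omega_y)-\P(f=\omega_x\vee\omega_y).
\]
The first event occurs if open arms join the left side to $x$, $x$ to $y$, and $y$ to the right side, and both sites have closed arms to the top and to the bottom. This requires four arms from each site to distance of order $\lambda n$, and then three arms in the half-plane. By separation of arms, its probability is at least $c\,\alpha_4(\lambda n)^2\lambda^4$.

On the second event, closing $x$ and $y$ creates a closed path from the bottom to the top which passes through both. The site that it visits second has four alternating arms to distance $cn$ within the half-plane. By (A2), the second event has probability at most $C\alpha_4(\lambda n)^2\lambda^{2+3}$. Fixing $\lambda$ small, we obtain $\hat f(\{x,y\})\ge c\,\alpha_4(n)^2$ for large $n$.

Let $V=D$, and let $K(x,\cdot)$ be uniform on the other sites in the class of $x$, where the classes are $W_1$, $W_2$ and the rest of $D$. For large $t$ we have $m_t\asymp n$. The function $\sum_{x\in W_1,y\in W_2}\chi_{\{x,y\}}$ is conserved, so
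\[
X_t-L_t\ge\frac1{|W_1||W_2|}\Bigl(\sum_{x\in W_1,\,y\in W_2}\hat f(\{x,y\})\Bigr)^2\ge c\,n^4\alpha_4(n)^4 .
\]
On the other hand $L_t\le\sum_xI_x^2\le Cn^2\alpha_4(n)^2$. \epf

\section{Spectral techniques and the formula at all times}\label{s.all}

At bounded times we compare $X_t$ with $Y_t$ by following the spectral sets. In \cite[Section 7]{BGS} one shows that a displaced set no longer looks like a spectral set. Here only a few of its points move, which is too little for that argument. We use instead that the \emph{move} is atypical when time is reversed: a point which jumps usually starts near other points of the set and lands far from all of them.

\begin{proposition}\label{p.short}
For all $t>0$, $\;|X_t-Y_t|\le C(1+t)^2\kappa^{1/640}\,\Psi_n(t\wedge1)$.
\end{proposition}

\pf Let $\lambda,R\ge1$ be parameters, and put $\tau=t\wedge1$, $s=\tau/\lambda$ and $\ell=\ell(s)$. We compare \eqref{e.levels} and \eqref{e.Y}, whose first levels agree.

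\medskip\noindent\emph{Large sets.} The sets with $|S|>1/s$ contribute at most $s\sum_x\|\partial_xP_{t/2}f\|^2$ to $X_t$, and at most $s\sum_xT_{\rho\tau}[\partial_xf]$ to $Y_t$. By Lemma \ref{l.tagged} and \eqref{e.sumphi}, both quantities are at most $C\Psi_n(\tau)/\lambda$.

\medskip\noindent\emph{Geometry of the other sets.} Let $\nu(S)=\hat f(S)^2$ if $2\le|S|\le1/s$, and $\nu(S)=0$ otherwise. Since $e^{-s|S|}\ge1/e$ on these sets, Lemma \ref{l.tagged} gives
\begin{equation}\label{e.nu}
\nu(x\in S)\le C\Phi_s(x)^2,\qquad\nu(x,z\in S)\le C\Phi_s(x,z)^2\le C\frac{\Phi_s(x)^2}{|x-z|}.
\end{equation}
Call $x$ \emph{isolated} in $S\subseteq D$ if $S\cap B(x,R)=\{x\}$. We claim that
\begin{equation}\label{e.iso}
\nu(x\text{ is isolated in }S)\le CR^{-1/10}\Phi_s(x)^2 .
\end{equation}
As $|S|\ge2$, we may assume that $R\le Cn$. If $\ell\le R^{1/10}$, sum over a second point $z$ of $S$. Since $\alpha_4(\ell,k)\le C\ell^2\alpha_4(k)$, the left side is at most
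\[
C\Phi_s(x)^2\ell^2\sum_{|z-x|>R}|z-x|^{-12/5}\le C\Phi_s(x)^2R^{-1/5}.
\]
Otherwise let $R'=R\wedge\ell\wedge n\ge cR^{1/10}$. The left side is at most $CT_s[E_{B(x,R')}\partial_xf]$, and
\[
0\le E_{B(x,R')}\partial_xf\le\theta_x(1,R')\,1_{\cB_x(R',n)}.
\]
Proposition \ref{p.arms} gives the bound $C\theta_x(1,R')\Phi_s(x)^2\le C\Phi_s(x)^2/R'$. This proves \eqref{e.iso}.

Put $A=t\sum_x\Phi_s(x)^2$. By \eqref{e.sumphi} and \eqref{e.doubling}, $A\le C(1+t)\lambda^2\Psi_n(\tau)$. The measure $K(x,\cdot)$ has mass at most $1$ and atoms at most $\kappa$. Splitting at distance $\kappa^{-1/2}$ shows that $\sum_{y\in D}K(x,y)/(1+|y-y_0|)\le C\sqrt\kappa$ for every $y_0\in\T$. So by \eqref{e.nu},
\begin{equation}\label{e.onejump}
t\sum_{x\ne z}\nu(x,z\in S)\sum_{y\in D\cap B(z,R)}K(x,y)\le CR^2\sqrt\kappa\,A .
\end{equation}

\medskip\noindent\emph{Sets that do not move.} The probability that no particle of $S$ jumps during $[0,t]$ is $\exp(-tr(S)+t\sum_{\{x,z\}\subseteq S}K(x,z))$. It differs from $e^{-tr(S)}$ by at most $t\sum_{\{x,z\}\subseteq S}K(x,z)$. So the part of $\sum_{2\le|S|\le1/s}\hat f(S)\E\hat f(\pi_tS)$ that comes from this event equals the corresponding part of $Y_t$, up to an error bounded by \eqref{e.onejump}.

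\medskip\noindent\emph{Sets that move.} Let $\mu$ be the product of $\nu$ and the law of the exchanges on $[0,t]$. Consider three events:
\begin{itemize}
\item $\cJ$: some particle of $S$ jumps;
\item $\cJ_1$: a particle starting at an isolated point of $S$ jumps;
\item $\cJ_2$: there are distinct $x,z\in S$ such that the particle from $x$ jumps, and $\pi_tx,\pi_tz$ are sites of $D$ at distance at most $R$.
\end{itemize}
By \eqref{e.nu} and \eqref{e.iso}, $\mu(\cJ)\le CA$ and $\mu(\cJ_1)\le CR^{-1/10}A$.

For $\cJ_2$, fix $x$ and $z$. If exactly one exchange involves these two particles, it is along an edge from $x$ to $D\cap B(z,R)$. This case is bounded by \eqref{e.onejump}. If at least two exchanges involve them, the last is along an edge from one particle to the ball of radius $R$ around the other. Such exchanges occur at rate at most $C\kappa R^2$, so this case has probability at most $Ct^2\kappa R^2$. Since $|S|\le1/s$, we get
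\[
\mu(\cJ_2)\le C(\sqrt\kappa+\kappa t/s)R^2A\le C(1+t)\lambda R^2\sqrt\kappa\,A .
\]

Reverse time on $[0,t]$ and replace $S$ by $\pi_tS$. This involution preserves the law of the exchanges, the counting measure on sets, and the event $\cJ$. If $\cJ\setminus\cJ_2$ occurs and $\hat f(\pi_tS)\ne0$, then $\cJ_1$ occurs for the image. Applying the Cauchy--Schwarz inequality on $\cJ\setminus\cJ_2$ and on $\cJ_2$ separately gives
\[
\sum_{2\le|S|\le1/s}\E\bigl[|\hat f(S)\hat f(\pi_tS)|\,1_\cJ\bigr]\le\sqrt{\mu(\cJ)\mu(\cJ_1)}+\sqrt{\mu(\cJ_2)\mu(\cJ)} .
\]

Take $R=\kappa^{-1/8}$. Adding up the errors,
\[
|X_t-Y_t|\le C(1+t)^2\bigl(\lambda^{-1}+\lambda^3\kappa^{1/160}\bigr)\Psi_n(\tau),
\]
and we choose $\lambda=\kappa^{-1/640}$. \epf

\pf[Proof of Theorem \ref{t.main}] The bound $X_t\ge Y_t/2$ is Lemma \ref{l.lower}. We have $Y_t\ge N_t\ge ce^{-t}\Psi_n(t\wedge1)$. For $t\le1$ this is \eqref{e.GPS}, and for $t\ge1$ it follows from $N_t\ge\frac14e^{-t}\sum_xI_x^2$ and \eqref{e.infl}. Also $q_t\ge te^{-t}K$, so $\kappa\le e^t\delta_t$. Proposition \ref{p.short} therefore gives
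\begin{equation}\label{e.first}
|X_t-Y_t|\le Ce^{2t}\delta_t^{1/640}\,Y_t .
\end{equation}

For $t\ge1$, Lemma \ref{l.tagged} and the bound $p_t(x,x)\ge e^{-tr_x}$ give
\[
0\le Y_t-L_t\le\sum_{x\ne y}e^{-t(r_x+r_y)}T_\rho[\partial_x\partial_yf]\le Ce^{-\rho t}\sum_xe^{-tr_x}I_x^2\le Ce^{-\rho t}L_t,
\]
because $\sum_z\alpha_4(|z|)^2<\infty$. Moreover $m_t^{-2}\le\delta_t+e^{-\rho t}$ and $m^2\alpha_4(m)^2\le Cm^{-2/5}$. By Theorem \ref{t.long},
\begin{equation}\label{e.second}
|X_t-Y_t|\le C(\delta_t+e^{-\rho t})^{1/5}\,Y_t .
\end{equation}
Use \eqref{e.first} if $t\le1+\frac1{2560}\log(1/\delta_t)$, and \eqref{e.second} otherwise. \epf

\pf[Proof of Corollary \ref{c.range}] The second assertion holds because $\delta_t\le\kappa\le Ck^{-2}$. For $t\le1$ we have $N_t\le Y_t\le N_t+\sum_xI_x^2\le CN_t$, so $X_t\asymp\Psi_n(t)$ by \eqref{e.GPS}. For $t\ge1$ we have $X_t\asymp L_t$ by Theorem \ref{t.long}. By \eqref{e.infl}, $I_x\le C\alpha_4(n)$, with a matching lower bound in the middle of $D$. For fixed $\lambda>0$, the local central limit theorem shows that the walk is within distance $\lambda n$ of its starting point with probability of order $\min\{1,n^2/(k^2t)\}$. Hence $L_t\asymp n^2\alpha_4(n)^2\min\{1,n^2/(k^2t)\}$, and $n^2\alpha_4(n)^2\asymp\Psi_n(1)$. \epf

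\section{Discussion}\label{s.disc}

\subsection{The error term}

The exponent $\beta$ that comes out of the proof of Theorem \ref{t.main} is very small. The example in Theorem \ref{t.long}, with $t\to\infty$, shows that it cannot exceed $1/4$. We do not know whether every $\beta<1/4$ is allowed at all times. When $\delta_t$ is of order one, for instance for the nearest-neighbour kernel at a fixed time, Theorem \ref{t.main} determines $X_t$ only up to constant factors.

\subsection{Other kernels and lattices}

We have not treated kernels whose degrees tend to zero on part of $V$. The scale $\ell(s)$ would then have to vary in space. We have also used the arm exponents of the triangular lattice, notably in \eqref{e.infl} near the corners, and we make no claim for the square lattice.

\end{document}
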